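\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\def\T{{\bf T}}\def\R{{\bf R}}\def\Z{{\bf Z}}
\def\a{\alpha}\def\d{\delta}\def\e{\varepsilon}\def\g{\gamma}\def\z{\zeta}
\def\cA{{\cal A}}\def\cC{{\cal C}}\def\cK{{\cal K}}\def\cT{{\cal T}}\def\cW{{\cal W}}
\def\dist{\mathop{\rm dist}}\def\tr{\mathop{\rm tr}}
\def\bE{\bar E}
\begin{document}
\title{Positive Lyapunov exponents without localization\\ for smooth quasi-periodic Schr\"odinger cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\abstract{\it For analytic quasi-periodic potentials, a positive Lyapunov exponent implies Anderson localization for almost every frequency and phase. This is due to Bourgain and Goldstein on the lattice, and to Binder, Kinzebulatov and Voda on the line. We prove that on the line the statement is false in the $C^\infty$ category. We construct one potential $V\in C^\infty(\T^2)$ such that, for all $\a\in[0,1]$ outside a set of arbitrarily small measure, the operator $-d^2/dt^2+V(t,x+t\a)$ has uniformly positive exponent on an interval containing its lowest band, while most of the states of this band are singular continuous. These states are carried by a set of energies of Hausdorff dimension zero which does not depend on $\a$. The main tool is a tomographic construction which lets a single potential act as independently prescribed potentials for different frequencies.}

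\section{Introduction}
Let $\T=\R/\Z$ and let $V\in C^\infty(\T^2)$ be real. For $\a\in\R$ and $x\in\T$ we consider the operator
$$H_{\a,x}=-\frac{d^2}{dt^2}+V(t,x+t\a)\qquad\hbox{on }L^2(\R).$$
The time-one map of the equation $H_{\a,x}u=Eu$ is a smooth cocycle on $\T\times SL(2,\R)$ over $x\mapsto x+\a$. We write $L(\a,E)$ for its Lyapunov exponent. The density of states is the measure
$$\nu_\a(B)=\int_\T\tr\big(1_{[0,1]}\,1_B(H_{\a,x})\,1_{[0,1]}\big)\,dx .$$
Up to normalization, its distribution function is the fibered rotation number. We define $\nu_\a^{sc}$ in the same way, using only the singular continuous part of $H_{\a,x}$.

\subsection{Two descriptions of the dynamics}
\paragraph{Reducibility.}
Where the exponent vanishes one expects the cocycle to be conjugate to a constant. Eliasson \cite{El} proved this for almost every energy near constant cocycles. Krikorian \cite{Kr} obtained a global theorem for bounded cocycles, and deduced that positive exponents are $C^\infty$-dense (see \cite{Av2} for general dynamics). By Avila and Krikorian \cite{AK} and Fayad and Krikorian \cite{FK}, for Diophantine $\a$ and almost every energy, a one-frequency Schr\"odinger cocycle is reducible or has positive exponent. This half of the theory does not need analyticity.

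\paragraph{Positive exponents.}
Where the exponent is positive, Oseledets' theorem describes the solutions for each $E$ and almost every $x$. This does not determine the spectral type, because the spectral measures may sit on the exceptional pairs $(E,x)$. The expected description is Anderson localization: pure point spectrum with exponentially decaying eigenfunctions. It can fail for Liouville frequencies \cite{AS} and for exceptional phases \cite{JS}.

For analytic potentials on the lattice, Bourgain and Goldstein \cite{BG} proved that a positive exponent implies localization for almost every frequency and phase. Binder, Kinzebulatov and Voda \cite{BKV} proved the same for the operators $H_{\a,x}$ with $V$ analytic. On the lattice, Ge and Jitomirskaya \cite{GJ} recently treated every Diophantine $\a\in\T$.

\subsection{The non-analytic situation}
Klein \cite{Kl} extended parts of this theory to Gevrey potentials. For H\"older potentials on the lattice, Chan, Goldstein and Schlag \cite{CGS} derived localization from a positive exponent for almost every frequency and phase, outside an exceptional set of energies. They left open whether this is optimal, and asked whether a smooth potential can have positive exponent and purely singular continuous spectrum for almost all parameters.

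Several pathologies of the smooth category are known, such as discontinuity of the exponent \cite{WY,XZ}. In these examples the frequency is fixed first and the potential is fitted to it. They therefore leave untouched any statement of the form ``for every $V$ and almost every $\a$''. To contradict such a statement, one potential has to produce exponentially precise resonances, at infinitely many scales, for a set of frequencies of positive measure.

\section{The main theorem and its corollaries}
\begin{theo}[Main theorem]\label{main}
For every $\e>0$ there exist $V\in C^\infty(\T^2)$, a compact interval $I$, a compact set $\cK\subset I$ of Hausdorff dimension zero, and a set $\cA\subset[0,1]$ of irrational numbers, of measure at least $1-\e$, such that for every $\a\in\cA$:
\begin{itemize}
\item[i)] $L(\a,E)\ge1$ for every $E\in I$;
\item[ii)] $\nu_\a(I)=1$ and $\nu_\a^{sc}(\cK)\ge1-\e$.
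\end{itemize}
\end{theo}

\begin{cor}[Failure of localization]
There are a $C^\infty$ potential, an interval $I$ and a set of Diophantine frequencies of positive measure for which the exponent is uniformly positive on $I$ and, for almost every $x$, the operator $H_{\a,x}$ has singular continuous spectrum in $I$.
\end{cor}
\begin{proof}
Take $\e<1$. By ii) there is singular continuous spectrum in $I$ for a set of $x$ of positive measure. This set is invariant under $x\mapsto x+\a$, so it has full measure. Almost every $\a\in\cA$ is Diophantine.
\end{proof}

In particular, on the line the exceptional energies in a theorem of the type of \cite{CGS} cannot be removed, and they may carry most of the states.

\begin{cor}[Singular rotation number]
For the same potential and frequencies, the fibered rotation number is neither absolutely continuous nor H\"older continuous on $I$.
\end{cor}
\begin{proof}
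Either property would give $\nu_\a(\cK)=0$.
\end{proof}

The second corollary contrasts with the H\"older continuity proved in \cite{GS} for analytic potentials on the lattice. We do not obtain \emph{purely} singular continuous spectrum, nor a set of frequencies of full measure. The proof also uses continuous time in an essential way.

\bigskip\noindent{\bf Question:} Does Theorem \ref{main} have an analogue on $\ell^2(\Z)$?

\paragraph{Outline.}
We start from a periodic row of distant wells. At each stage we have long blocks, on which many eigenvalues are exactly prescribed. We pair identical blocks and put their eigenvalues in resonance, so that each eigenfunction splits between two blocks. In the limit the spectral measure has no atoms. Small random shifts keep different pairs apart, and this preserves the exponent.

The required corrections depend on $\a$. Section \ref{sec:sundial} realizes corrections which are piecewise constant in $\a$ by a single potential, outside a small set of lines. The remaining dependence on $\a$ is removed to high order by a moment problem in the wells (Section \ref{sec:tune}).

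Several ideas are borrowed. Section \ref{sec:sundial} is a quantitative relative of Falconer's theorem on sets with prescribed projections \cite{Fa}; it combines filtered backprojection with the narrow spikes of Menshov's correction theorem. Hierarchies of thin bands with positive exponent appear in the limit-periodic examples of \cite{Av1,DG}. Flattening by very small smooth perturbations is used in \cite{WY}, and random piecewise constant shifts in \cite{Ch}. Lemma \ref{stab} is a simple Cartan-type estimate.

\section{Rough estimates}
\subsection{Notation}
Fix a function $U\le0$ supported in $(0,1)$, symmetric about $1/2$, vanishing on $[1/3,2/3]$, and with $|U^{(j)}|\le C^{j+1}j^{2j}$. Normalize it so that the lowest eigenvalue of $-d^2/dt^2+U$ on $\R$ is $-1$. Put $C_0=\|U\|_\infty+1$. Constants $c,C$ depend only on $U$. Fix $\theta\in(0,1/100)$ small in terms of $U$, and set $I=[-1-\theta,-1+\theta]$.

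Let $m_0$ be a large integer, and for $k\ge1$ define
\begin{gather*}
m_k=2^{m_{k-1}},\qquad b_k=m_k^3,\qquad Q_k=m_k^{20},\qquad \d_k=e^{-m_k^2},\qquad \rho_k=\d_k^{1.1},\\
\g_k=m_{k-1}^{-1/10},\qquad R_k=2^{\lceil\g_km_k^2\rceil},\qquad P=Q_1 .
\end{gather*}
All inequalities are claimed for $m_0$ large, uniformly in $k$, and $o(1)$ refers to $m_0\to\infty$.

We construct the potential on $(\R/P\Z)\times\T$ and rescale at the end. For $z=(x,\a)\in\Omega=\T\times[0,1)$ put
$$V^z(t)=V(t,x+t\a),\qquad Sz=(x+P\a,\a),$$
so that $V^{Sz}(t)=V^z(t+P)$. A smooth real function $g(t,y)$ has \emph{size} $(a,R)$ if it extends holomorphically to $|{\rm Im}\,y|<1/R$ and satisfies there $|\partial_t^jg|\le a(j^2R)^j$ for all $j\ge0$.

The initial potential is $V_1(t,y)=U(t-P/2)$ for $0\le t<P$. The intervals $[P/2,P/2+1]+P\Z$ are the \emph{wells}. We label a well by its centre.

\subsection{Dirichlet problems}
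Let $q$ be a potential on $J=[a,b]$, with $|J|\ge1/2$ and $|q|\le C_0$, and let $|E|\le C_0+2$. Write $H_J(q)$ for the Dirichlet operator, and $\lambda_n,\psi_n$ for its eigenvalues and normalized eigenfunctions. Put $D_J(E)=u(b)$, where $u$ is the solution with $u(a)=0$, $u'(a)=1$. We use the following standard facts (see \cite{PT} for the product formula).

\begin{itemize}
\item[(F1)] Transfer matrices over $J$ are bounded by $e^{C|J|}$, also for complex $q$ and after adding $w$ with $\|w\|_1\le1$. We have
$$D_J(E)=|J|\prod_n\frac{\lambda_n-E}{(\pi n/|J|)^2}.$$
For real $q$, $\sum(\lambda_n+C_0+1)^{-1}\le C|J|$ and $\sum\psi_n(t)^2(\lambda_n+C_0+1)^{-1}\le C$.
\item[(F2)] The Green function is $G_J(t,t')=D_{[a,t]}D_{[t',b]}/D_J$ for $t\le t'$. The derivative of $D_J$ with respect to $q$ has kernel $D_{[a,t]}D_{[t,b]}$.

Let $q$ be real and $d=\min(1,\dist(E,\sigma(H_J)))$. Then $|G_J|\le C/d$ and $|D_J|\ge de^{-C|J|}$. Hence $D_J$ does not vanish after adding a complex $w$ with $\|w\|_1\le cd$. Real changes of $E$ and $q$ of size at most $\eta\le d/4$ change $\log|D_J|$ by at most $C\eta|J|/d$.
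\item[(F3)] For $a<p_1<p_2<b$,
$$D_{[a,b]}D_{[p_1,p_2]}=D_{[a,p_2]}D_{[p_1,b]}-D_{[a,p_1]}D_{[p_2,b]}.$$
\item[(F4)] An extra Dirichlet condition changes the eigenvalue counting function by at most one.

Suppose $J$ has integer endpoints and $q,q'$ are real with $\|q-q'\|_\infty\le c$. If their transfer matrices over each $[n,n+1]$ differ by at most $\eta$ for all real $|E|\le C_0+2$, then their eigenvalues below $1$ differ by at most $C\eta$. Indeed the Pr\"ufer angle over a unit interval increases with $E$ at a rate at least $c$.
\end{itemize}

\begin{lemme}\label{growth}
Let $q$ be real, with $\|q-V_1\|_\infty\le\theta/2$.
\begin{itemize}
\item[a)] If $|E+1|\le2\theta$, the transfer matrix over any interval $J$ has norm at most $Ce^{1.1|J|}$.
\item[b)] Let $J$ have integer endpoints and $|J|\ge P$. Assume that, for $1\le j<k$, every interval of length $2\rho_j$ in $(-\infty,0)$ contains at most $|J|m_{j+1}^{-3}$ eigenvalues of $H_J$. If ${\rm Re}\,E\in I$, $|{\rm Im}\,E|\le\theta$ and $\dist(E,\sigma(H_J))\ge\rho_k$, then $|D_J(E)|\ge e^{0.95|J|}$.
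\item[c)] Let $E\in I$, $|J|=b_k$ and $|D_J(E)|\ge\frac12e^{0.9b_k}$. A solution bounded by $C$ at the ends of $J$ satisfies $|u|+|u'|\le\d_k^{100}$ on the middle half of $J$. If it vanishes at one end, this holds on the three quarters next to that end.
\end{itemize}
\end{lemme}
\begin{proof}
Part a) is Gronwall's lemma, since the wells have density $1/P$. Part c) follows from a) and the formula $u(t)=(u(a)D_{[t,b]}+u(b)D_{[a,t]})/D_J$.

For b), let $E_*=-1-\theta$. Let $v=u'/u$, where $u$ is the solution defining $D_J(E_*)$. Then $v'\ge V_1+1+\theta/2-v^2$, so the condition $v\ge1$ persists outside the wells. By comparison with the ground state of $U$, if $v\ge1$ on entering a well, then $v\ge-C$ inside it and $v\ge-1$ on leaving it. Then $v$ is back above $1$ within time $4/\theta$. Hence $E_*$ is below the spectrum and $D_J(E_*)\ge e^{0.99|J|}$.

Now $|D_J(E)|/D_J(E_*)=\prod|\lambda_n-E|/(\lambda_n-E_*)$. By (F1), the factors with $\lambda_n>-1/2$ contribute at least $e^{-C\theta|J|}\ge e^{-0.01|J|}$. By Sturm's theorem there are at most $C|J|/P$ other factors, and each is at least $|\lambda_n-E|$. Their product is therefore at least
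$$\rho_1^{C|J|/P}\prod_{j<k}\rho_{j+1}^{|J|m_{j+1}^{-3}}\ge e^{-0.01|J|}.\qedhere$$
\end{proof}

\section{One potential for many frequencies}\label{sec:sundial}
In this section $Q=Q_k$ for some $k\ge2$. An \emph{$r$-cell} is a half-open dyadic rectangle $\Delta\subset\Omega$, with side $r$ in $x$ and side $rQ^{-3}$ in $\a$. It carries affine coordinates $\z=(\z_1,\z_2)\in[-1,1]^2$. If $(x_\Delta,\a_\Delta)$ is its centre, then
\begin{equation}\label{ridge}
x+t\a=x_\Delta+t\a_\Delta+\tfrac r2(\z_1+tQ^{-3}\z_2).
\end{equation}
So if $V$ has size $(C_0,1/(100r))$, then $V^z$ is holomorphic in $\z$ and bounded by $C_0$ for $|\z_1|,|\z_2|\le100$ and $0\le t\le Q$. We call this set of $\z$ the \emph{polydisc} of the cell.

A family $\cC$ of $r$-cells is a \emph{base} if the sets $S^n\Delta$, for $\Delta\in\cC$ and $0\le n<Q/P$, are pairwise disjoint. Their union is the \emph{tower} over $\cC$.

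The next proposition says that one potential can imitate point interactions chosen independently on each cell.

\begin{prop}\label{sundial}
Let $\cC$ be a base of $r$-cells. Let $Z\ge Q$ be a power of $2$ with $Z/r\le e^Q$, and put $\hat r=rZ^{-50}$. Let $\cT\subset(0,P)$ be a set of at most $Z$ nodes. For each $\Delta\in\cC$ and $t\in(\cT+P\Z)\cap[0,Q)$, let $\beta_{\Delta,t}$ be a real polynomial of degree at most $Q$, bounded by $1$ on $[-1,1]$.

Then there are functions $g_\tau$, $\tau\in\cT$, of size $(\hat r^{-3}/Z,1/(100\hat r))$ and supported in the layer $|t-\tau|\le1/Z$, and there is a family $\hat\cC$ of $\hat r$-cells which fills a proportion at least $1-CQ^{-2}$ of each $\Delta\in\cC$, with the following property. If $z\in\Delta$ lies in a cell of $\hat\cC$, $t\in(\tau+P\Z)\cap[0,Q)$ and $\mu$ is a complex number with $|\mu|\le10$, then
\begin{equation}\label{sun}
\Big|\int_{|u|\le1/Z}e^{\mu u}g_\tau^z(t+u)\,du-\beta_{\Delta,t}(\z_1+tQ^{-3}\z_2)\Big|\le e^{-Q^2},
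\end{equation}
where $\z$ denotes the coordinates of $z$ in $\Delta$.
\end{prop}
\begin{proof}
Fix an even function $\vartheta:\R\to[0,1]$, supported in $[-1,1]$, equal to $1$ near $0$, and with $|\vartheta^{(j)}|\le C^{j+1}j^{2j}$. Its Fourier transform $\kappa$ is entire, and $|\kappa(v)|\le Ce^{-c\sqrt{|v|}}$ for $|{\rm Im}\,v|\le1$. The integral of $\kappa$ on each horizontal line is $1$, and its higher moments on $\R$ vanish. Write $\kappa_A(v)=A\kappa(Av)$, and put
$$A=Q^{15}/r,\qquad N=4AZ,\qquad \Theta(y)=\sum_{n\in\Z}\kappa_{Z^{20}}(y+n).$$
The function $\Theta$ is a trigonometric polynomial of mean $1$. It is at most $e^{-Q^4}$ in modulus when $\dist(y,\Z)\ge Z^{-5}$.

Fix $\tau$. Let $Y_j$ be the distinct $\a$-sides of the cells, and $\a_j$ their midpoints. Define $f_j$ on $\T$ as follows. For each $\Delta$ with side $Y_j$ and each $t\in(\tau+P\Z)\cap[0,Q)$, set
$$f_j(x_\Delta+t\a_j+rv/2)=\beta_{\Delta,t}(v),\qquad|v|<1.$$
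These arcs are disjoint because $\cC$ is a base. Set $f_j=0$ elsewhere. Put
$$F_j(y)=(f_j*\kappa_A)(y)\,(1-\Theta(Ny))=\sum_lF_{j,l}e^{2\pi ily},\qquad\chi_j=1_{Y_j}*\kappa_A .$$
Since $1-\Theta$ has mean zero, only frequencies with $AZ\le|l|\le5Z^{36}/r$ occur. Moreover $\sum_l|F_{j,l}|\le CZ^{35}/r$. Write $\chi_j(\a)=\int\hat\chi_j(\xi)e^{2\pi i\xi\a}d\xi$; the function $\hat\chi_j$ is supported in $[-A,A]$. Define
$$g_\tau(\tau+u,y)=\sum_{j,l}F_{j,l}\,e^{2\pi ily}\,|l|\,\hat\chi_j(lu),$$
extended periodically in the first variable. This function is real and supported in $|u|\le1/Z$. It has the stated size because there are at most $Q^3/r$ indices $j$. The substitution $\xi=lu$ gives the exact formula
\begin{equation}\label{exact}
\int e^{\mu u}g_\tau^z(t+u)\,du=\sum_{j,l}F_{j,l}\,e^{2\pi il(x+t\a)}\,\chi_j\Big(\a+\frac\mu{2\pi il}\Big).
\end{equation}

Call $z\in\Delta$ exceptional if $\max|\z_i|>1-2Q^{-2}$, or if $\dist(N(x+t\a),\Z)\le Z^{-5}$ for one of the at most $QZ$ times $t$. Let $\hat\cC$ consist of the $\hat r$-cells in the cells of $\cC$ which contain no exceptional point. They fill the stated proportion.

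Let $z$ be non-exceptional, with $\a\in Y_{j_0}$. Since $|\mu/2\pi l|\le1/A$, the decay of $\kappa$ shows that the last factor in (\ref{exact}) is $1_{j=j_0}+O(e^{-Q^4})$. So (\ref{exact}) equals $F_{j_0}(x+t\a)+O(e^{CQ-Q^4})$. By (\ref{ridge}), the point $x+t\a$ lies in the arc of $(\Delta,t)$, at distance at least $rQ^{-2}/2$ from its ends. Convolution with $\kappa_A$ preserves polynomials, and $|\beta_{\Delta,t}(v)|\le|2v|^Q$ for $|v|\ge1$. Hence $f_{j_0}*\kappa_A$ differs from $f_{j_0}$ at this point by at most $e^{-Q^4}$. Finally $|\Theta(N(x+t\a))|\le e^{-Q^4}$.
\end{proof}

\section{Blocks and the inductive step}
A \emph{type} of level $k$ is a set $\cW$ of wells in $[b_k,Q_k-b_k]$, called \emph{marked}, together with numbers $a_p\in I$ for $p\in\cW$. A \emph{structure of level $k$} consists of:
\begin{itemize}
\item a potential $V_k$ of size $(C_0,R_k)$;
\item an interval $J_k\subset P/2+[1/3,2/5]$ of length at least $1/m_k$, such that $V_k=0$ for $t\in J_k$;
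\item a union $G_k\subset\Omega$ of dyadic squares of side $1/R_k$, such that the sets $S^nG_k$, $0\le n<Q_k/P$, are disjoint;
\item a type for each of these squares, with at most $e^{m_{k-1}^2}$ types in all.
\end{itemize}
We require the following for every $z\in G_k$, for the potential $V_k^z$.
\begin{itemize}
\item[(H1)] $H_{[0,Q_k]}$ has distinct eigenvalues $E_p$, $p\in\cW$, with $|E_p-a_p|\le\d_k^{10}$. Each is at distance at least $e^{-2m_k}$ from the rest of the spectrum. The normalized real eigenfunction $\psi_p$ satisfies $|\psi_p(p)|\ge1/m_k$.
\item[(H2)] For $K=[0,b_k]$ and $K=[Q_k-b_k,Q_k]$, we have $\dist(E_p,\sigma(H_K))\ge e^{-2m_k}$ and $|D_K(E_p)|\ge e^{0.9b_k}$.
\item[(H3)] On the copy of $J_k$ in a well $n$, the function $\frac12(\psi_p^2+(\partial_t\psi_p)^2/E_p)$ is a constant ${\sf B}_{pn}$. The matrix $({\sf B}_{pn})_{p,n\in\cW}$ has an inverse of norm at most $m_k$ on $\ell^\infty$.
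\end{itemize}
The meaning of ${\sf B}$ is that, on this copy of $J_k$,
\begin{equation}\label{square}
\psi_p^2={\sf B}_{pn}+c_+e^{2\sqrt{-E_p}\,u}+c_-e^{-2\sqrt{-E_p}\,u},\qquad|c_\pm|\le C,
\end{equation}
where $u\in[0,1]$ is the position in the well.

If $S^nz\in G_k$, we call $nP+[0,Q_k]$ a \emph{block} of level $k$ of $z$. It inherits marked wells and functions $\psi_p$, which we extend by zero. Distinct blocks do not overlap. Let $\Omega_k$ be the set of $z$ for which the well in $[0,P]$ is marked in some block of level $k$.

For $k=1$ take $G_1=\Omega$, $J_1=P/2+[1/3,2/5]$, one marked well $p$, and $a_p=-1$. Up to errors $O(e^{-P/3})$, the function $\psi_p$ is the even ground state of $U$, and ${\sf B}=\psi_p(p)^2/2$. So (H1)--(H3) hold, and $\Omega_1=\Omega$. Put $\cA_1=[0,1)$.

We shall also maintain the following condition on $\a$.
\begin{itemize}
\item[(W$_j$)] For every $x$ and every interval $J$ with integer endpoints and $|J|\ge m_{j+2}$, each interval of length $3\rho_j$ in $(-\infty,0)$ contains at most $|J|m_{j+1}^{-3}$ eigenvalues of $H_J(V_{j+1}^{(x,\a)})$.
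\end{itemize}

\begin{prop}\label{step}
Suppose that structures of levels $1,\dots,k$ have been obtained by this proposition, and that {\rm(W$_j$)} holds for $j<k$ on a set $\cA_k$. Then there are a structure of level $k+1$ and a set $\cA_{k+1}\subset\cA_k$ with the following properties.
\begin{itemize}
\item[a)] $V_{k+1}-V_k$ has size $(\d_k^{0.9},R_{k+1})$. It is a finite sum of functions of sizes $(\eta_i,\eta_i^{-C\g_k})$, with $\sum\eta_i^{1/2}\le\d_k^{1/3}$.
\item[b)] {\rm(W$_k$)} holds on $\cA_{k+1}$, and $|\cA_k\setminus\cA_{k+1}|\le1/m_{k+1}$.
\item[c)] $|(\Omega_k\setminus\Omega_{k+1})\cap(\T\times\cA_k)|\le m_{k+1}^{-1/2}$.
\item[d)] The marked wells of a block of level $k+1$ are the marked wells of certain blocks of level $k$ inside it. They are matched in couples $\{p,p^*\}$, with $p$ and $p^*$ in different blocks of level $k$. With primes denoting level $k+1$, we have $|a_p'-a_p|\le3\d_k$ and
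$$\|\psi_p-c_p\psi'_p-c_p^*\psi'_{p^*}\|_2\le\d_k^{1/2},\qquad c_p^2+c_p^{*2}=1,\qquad|c_p|,|c_p^*|\le0.95 .$$
\end{itemize}
\end{prop}

The proof occupies the next three sections, in which
$$m=m_k,\quad b=b_k,\quad\d=\d_k,\quad\rho=\rho_k,\quad\g=\g_k,\quad R=R_k,\quad M=m_{k+1},\quad Q=M^{20}.$$
``Block'' will mean block of level $k$. Note that $Q^C\le R\le\d^{-\g}$ for every fixed $C$, and that $\g=o(1)$.

\section{Towers, pairs and shifts}
\subsection{The tower}
Let $r_0=R^{-2}$. We construct a base $\cC_0$ of $r_0$-cells whose tower has measure at least $1-C/Q$.

By Dirichlet's theorem, for $\a$ outside a set of measure $2Q^{-2}$ there is a reduced fraction $l/N$ with $Q^3\le N\le Q^5$ and $|NP\a-l|\le Q^{-5}$. For each dyadic interval of length $r_0Q^{-3}$ containing such an $\a$, fix such a fraction. The arcs $[jl/N,(jl+1)/N)$, $0\le j<N$, tile $\T$. Take those for which $j$ is a multiple of $Q/P$ and $j+Q/P\le N$. Keep the cells lying in these arcs at distance at least $1/(NQ)$ from the ends. They form a base with the required measure.

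Discard the cells for which some $S^n\Delta$, $0\le n<Q/P$, is not contained in a single dyadic square of side $1/R$. This removes measure at most $CQ^2/R$ from the tower. The blocks inside $[0,Q]$, and their types, are now constant on each cell.

\subsection{Pairs and shifts}
Fix $\Delta\in\cC_0$ and cut $[0,Q]$ into segments of length $M$. Ignore the segments in the two \emph{end intervals} $[0,M^3]$ and $[Q-M^3,Q]$. In each other segment, match blocks of the same type in pairs, leaving at most one block of each type. The unpaired blocks cover a proportion of $[0,Q]$ at most
\begin{equation}\label{unpaired}
(e^{m_{k-1}^2}+2)Q_k/M+2M^3/Q\le M^{-0.9}.
\end{equation}
Let $(B_1,B_2)$ be a pair, with $B_1$ on the left. A \emph{couple} $(p_1,p_2)$ consists of a marked well of $B_1$ and the corresponding well of $B_2$; thus $a_{p_1}=a_{p_2}$. The \emph{core} of a block is obtained by removing a length $b/2$ at each end. The five \emph{outer intervals} of the pair are the two end intervals and the three components of $[0,Q]$ minus the two cores.

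Cut $[0,Q]$ also into \emph{stretches} of length $M^4$. Choose a number in $[0,\d]$ for each stretch and for each pair. Let $\xi_\Delta(t)$ be the number of the stretch containing $t$, plus the number of a pair if $t$ lies in one of its cores. For a couple, let $\bE$ be $a_{p_1}$ plus the value of $\xi_\Delta$ on the cores of its pair.

Call $z\in\Delta$ \emph{good} if the potential $V_k^z+\xi_\Delta$ has these two properties:
\begin{itemize}
\item its Dirichlet eigenvalues below $1/2$ on distinct stretches are at least $\d^{1.05}$ apart;
\item for each couple, $\bE$ is at distance at least $\d^{1.05}$ from the Dirichlet spectra of the five outer intervals.
\end{itemize}
Take the numbers independent and uniformly distributed. The number of a stretch translates its spectrum and does not affect the other stretches. The number of a pair translates $\bE$ and does not affect its outer intervals. So a given $z$ fails to be good with probability at most $CQ^3\d^{0.05}$. By Fubini's theorem we can fix the numbers so that the good points fill a proportion at least $1-\d^{0.04}$ of $\Delta$.

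\subsection{Realizing the shifts}\label{sec:shift}
Cut each unit interval of $[0,P]$ into pieces. One piece is $J_k$, and all the others have length between $R^{-2}/2$ and $R^{-2}$. On each piece take the Gauss quadrature rule with $m^2$ nodes $\tau$ and weights $\omega_\tau>0$. The distance from a node to the ends of its piece is at least $cm^{-4}$ times the length of the piece.

Apply Proposition \ref{sundial} with $Z=R^4$ and the constants $\beta_{\Delta,t}=\omega_\tau\xi_\Delta(t)/2\d$. Put
$$g=2\d\sum_\tau g_\tau,\qquad V'=V_k+g .$$
Then $\hat r_0=R^{-202}$, and $g$ has size $(\d^{0.95},1/(100\hat r_0))$.

\begin{lemme}\label{shift}
Let $z\in\Delta$ lie in a cell of $\hat\cC_0$. On any interval of $[0,Q]$ with integer endpoints, the Dirichlet eigenvalues below $1$ of $V'^z$ and of $V_k^z+\xi_\Delta$ differ by at most $C\d^{1.9}$.
\end{lemme}
\begin{proof}
Let $\phi$ be a product of two solutions for $V_k^z$ on $[n,n+1]$, with bounded initial data and energy. The size of $V_k$ and the differential equation give $|\phi^{(j)}|/j!\le C(Cm^4R)^j$ for $j\le m^2$. On a copy of $J_k$ we have $|\phi^{(j)}|\le C^{j+1}$. So on each piece $\phi$ is within $\d^{10}$ of a polynomial of degree less than $m^2$, and the quadrature integrates $\phi$ with an error $O(\d^{10})$.

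By Cauchy's estimate in $\mu$, (\ref{sun}) gives
$$\Big|\int u^jg_\tau^z(t+u)\,du-\beta_{\Delta,t}1_{j=0}\Big|\le j!\,e^{-Q^2}.$$
Expand $\phi$ to order $m^2$ in each layer. The remainder is at most $C(Cm^4R/Z)^{m^2}$, which is negligible against $\hat r_0^{-3}$. Hence $|\int_n^{n+1}\phi\,(g^z-\xi_\Delta)|\le\d^5$.

The first order terms of the two transfer matrices in their expansions about $V_k^z$ thus agree up to $C\d^5$. The higher order terms are $O(\d^{1.9})$. We conclude by (F4).
\end{proof}

\subsection{Counting eigenvalues}
We prove b) for any potential $V_{k+1}$ with $\|V_{k+1}-V'\|_\infty\le\d^{1.7}$. Let $X$ be the set of good points in the cells of $\hat\cC_0$. The tower over $X$ has measure at least $1-C/Q$.

If $z\in X$, an interval of length $10\rho$ in $(-\infty,1/4)$ meets the spectrum of $V'^z$ on at most one stretch. By (F4) it contains at most $CM^4+2Q/M^4\le CQ/M^4$ eigenvalues of $H_{[0,Q]}(V'^z)$.

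Let $\cA_{k+1}$ be the set of $\a\in\cA_k$ such that:
\begin{itemize}
\item the slice at $\a$ of the tower over $X$ has measure at least $1-M^{-4}$;
\item $|NP\a-l|\le\d^4$ for a reduced fraction $l/N$ with $\d^{-3}\le N\le\d^{-4}$.
\end{itemize}
We lose measure at most $CM^{-16}+2\d\le1/M$.

Let $\a\in\cA_{k+1}$, $x\in\T$ and $|J|\ge m_{k+2}=2^M$. By the second condition, an arc of length $2\d^3$ contains at most $C\d^3|J|/P$ of the points $nP\a$ with $nP\in J$. Average over $|x'-x|<\d^3$. We find $z'=(x',\a)$ such that $S^nz'$ lies outside the tower for a proportion at most $CM^{-4}$ of these $n$. Thus, up to a total length $C|J|M^{-4}$, the interval $J$ is a union of intervals $nP+[0,Q]$ with $S^nz'\in X$.

By (F4), an interval of length $10\rho$ in $(-\infty,1/4)$ contains at most $C|J|M^{-4}$ eigenvalues of $H_J(V'^{z'})$. Since $\|V_{k+1}^{(x,\a)}-V'^{z'}\|_\infty\le\rho$, this proves (W$_k$).

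\subsection{Non-resonant cells}\label{sec:nonres}
For a couple, put
$$D_0=D_{[0,p_1]}D_{[p_2,Q]},\qquad D_1=D_{[0,p_2]},\qquad D_2=D_{[p_1,Q]}.$$
On each cell of $\hat\cC_0$, apply Lemma \ref{stab} of the appendix to the following functions of $z$, taken for the potential $V'^z$ at $E=\bE$, for all couples and all their outer intervals $O$:
$$D_0,\qquad\partial_ED_1,\qquad\partial_ED_2,\qquad D_O,\qquad(\partial_ED_O)^2-D_O\,\partial_E^2D_O .$$
Let $r_1=\hat r_0Q^{-21}$. Let $\cC_1$ be the family of $r_1$-cells which contain a point $z_0$ that is good, is stable in the sense of that lemma, and lies in $\T\times\cA_k$. Fix such a point in each cell.

At $z_0$, Lemma \ref{shift} gives $\dist(\bE,\sigma(H_O))\ge\d^{1.05}/2$. So $|D_O|\ge e^{-CQ}$, and
$$\frac{(\partial_ED_O)^2-D_O\,\partial_E^2D_O}{D_O^2}=\sum_n(\lambda_n-\bE)^{-2}\le CQ\d^{-2.1}.$$
For $j<k$, the potential $V'$ is within $\rho_j/2$ of $V_{j+1}$. Hence (W$_j$) and Lemma \ref{growth} b) give $|D_K|\ge e^{0.95M^3}$ at $z_0$ for the end intervals $K$. By stability, on the whole cell we have
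\begin{equation}\label{nonres}
\dist(\bE,\sigma(H_O(V'^z)))\ge10\rho,\qquad|D_K(\bE)|\ge e^{0.94M^3}.
\end{equation}

\section{Resonances}
Fix a real point $z$ in a cell of $\cC_1$ and a couple, and put $q=V'^z$. The functions $\psi_{p_1},\psi_{p_2}$ are those of (H1), for the potential $V_k^z$.

\subsection{The spectrum near $\bE$}
\begin{lemme}\label{glue}
Let $w$ be real with $\|w\|_\infty\le\d^{1.7}$, and let $J$ have its endpoints in $\{0,p_1,p_2,Q\}$. The number of eigenvalues of $H_J(q+w)$ within $4\rho$ of $\bE$ equals the number of blocks $B_1,B_2$ contained in $J$. Their normalized eigenfunctions are within $\d^{0.7}$ of the span of the corresponding $\psi_{p_i}$, both in $L^2$ and uniformly together with the first derivative.

If $w=0$, these eigenvalues are within $\d^{1.85}$ of $\bE$, and $H_{[0,Q]}$ has an eigenvalue within $\d^{50}$ of that of $H_{[0,p_2]}$.
\end{lemme}
\begin{proof}
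The potential $q+w$ is within $\d^{0.9}$ of $V_k^z$. By (H1), $H_{B_i}(q+w)$ has one eigenvalue $\tilde E_i$ near $a_{p_i}$, isolated by $e^{-2m}/2$, with eigenfunction $\tilde\psi_i=\psi_{p_i}+O(\d^{0.8})$.

By (H2) and (F2), Lemma \ref{growth} c) applies to the intervals of length $b$ at the ends of $B_i$, at all energies within $\d^{0.8}$ of $a_{p_i}$. In particular $\psi_{p_i}$ and $\tilde\psi_i$ are at most $\d^{100}$ outside the core. Hence the eigenvalue of $V_k^z+\xi_\Delta$ on $B_i$ is $\bE+O(\d^{10})$. Lemma \ref{shift} gives $|\tilde E_i-\bE|\le C\d^{1.9}+\|w\|_\infty$.

The point $p_i$ cuts $B_i$ in two halves. Neither has a Dirichlet eigenvalue $\lambda$ within $\d^{1/4}$ of $\bE$. Indeed $\lambda\ne\tilde E_i$, because $\tilde\psi_i(p_i)\ne0$. By (F2) we would then have $G_{B_i}(p_i,p_i;\lambda)=0$, whereas (F1) gives
$$|G_{B_i}(p_i,p_i;\lambda)|\ge cm^{-2}\d^{-1/4}-Ce^{2m}>0 .$$

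Let $f$ be a normalized eigenfunction of $H_J(q+w)$ with $|E-\bE|\le4\rho$. Split it by a partition of unity whose transitions lie inside $B_1$ and $B_2$, at distance between $b/4$ and $b/4+1$ from their ends. On the transitions $|f|+|f'|\le\d^{100}$. So each part solves the Dirichlet problem on an outer interval, on a half of a block, or on a block, with an error $O(\d^{100})$.

By (\ref{nonres}) and the previous paragraph, the parts of the first two kinds have norm at most $\d^{90}$. A part of the third kind is within $\d^{90}$ of a multiple of $\tilde\psi_i$. This bounds the number of eigenvalues and gives the $L^2$ estimate. The uniform estimate follows from the differential equation.

Conversely, the $\tilde\psi_i$, cut off near the ends of their blocks, are approximate eigenfunctions of $H_J$ with disjoint supports and errors $O(\d^{100})$. This gives the remaining assertions.
\end{proof}

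Now let $w$ be complex with $\|w\|_1<c\rho$, and let $|E-\bE|<2\rho$. By Lemma \ref{glue}, (F2) and the argument principle, each of $D_1,D_2$ has exactly one zero $e_i(w)$ in this disc, and
$$|e_i(w)-e_i(0)|\le C\|w\|_1 .$$
The functions $D_{[0,p_1]}$, $D_{[p_1,p_2]}$, $D_{[p_2,Q]}$ and $k_i=D_i/(E-e_i)$ have no zero there. By (F3), the eigenvalues on $[0,Q]$ in this disc are the zeros of
\begin{equation}\label{char}
F(E)=(E-e_1)(E-e_2)-T,\qquad T=\frac{D_0}{k_1k_2}.
\end{equation}

The five zero-free functions have modulus at most $e^{CQ}$, and at least $e^{-CQ}$ at $(E,w)=(\bE+\rho,0)$. By the Borel--Carath\'eodory inequality,
\begin{equation}\label{lip}
\hbox{their logarithms are }(CQ/\rho)\hbox{-Lipschitz for }|E-\bE|\le\rho,\ \|w\|_1\le c\rho/2 .
\end{equation}
So they are constant up to a factor $1+o(1)$ when $|E-\bE|$ and $\|w\|_1$ are $O(\d^{1.5})$. The same then holds for $T$.

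Let $f_1,f_2$ be the normalized eigenfunctions for $e_1(0),e_2(0)$. Taking residues in $G_{[0,p_2]}(p_1,p_1)$ and $G_{[p_1,Q]}(p_2,p_2)$ gives
$$T=(1+o(1))\,\frac{f_1(p_1)^2f_2(p_2)^2}{D_{[p_1,p_2]}^2}.$$
As $p_2-p_1\le M$, Lemma \ref{growth} a) shows that $T(\bE,0)\ge e^{-3M}$. The last assertion of Lemma \ref{glue} and (\ref{char}) show that $T(\bE,0)\le2\d^{50}$.

Define a constant $s>0$, for the given cell and couple, by taking $s^2=2T(\bE,0)$ at the point $z_0$. Put $E^\pm=\bE\pm s$. We have $T=(1+o(1))D_0/(\partial_ED_1\,\partial_ED_2)$, and these three functions are stable at $z_0$. Hence on the whole cell
\begin{equation}\label{T}
e^{-1.5M}\le s\le\d^{20},\qquad0.49\le T(\bE,0)/s^2\le0.51 .
\end{equation}

\subsection{The equations to be solved}
We want $E^+$ and $E^-$ to be eigenvalues. Put
\begin{gather*}
d_i=D_i(E^+)-D_i(E^-),\qquad u_i=\frac{D_i(E^+)+D_i(E^-)}{d_i},\\
X=\frac{D_0(E^+)-D_0(E^-)}{d_1d_2},\qquad Y=2\,\frac{D_0(E^+)+D_0(E^-)}{d_1d_2}.
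\end{gather*}
The two conditions $D_1D_2=D_0$ at $E^\pm$ amount to $u_1+u_2=2X$ and $u_1u_2+1=Y$. They hold when the following two quantities vanish:
$$\Phi_{p_1}=s\big(u_1-X-\sqrt{X^2+1-Y}\big),\qquad\Phi_{p_2}=s\big(u_2-X+\sqrt{X^2+1-Y}\big).$$
Thus each marked well $p$ of a paired block carries one equation $\Phi_p=0$. Let $\Gamma_p(t)$ be the kernel of the derivative of $\Phi_p$ with respect to the potential.

\begin{lemme}\label{phi}
For the potential $q+w$ with $\|w\|_1<\d^{1.5}$, we have $d_i=(2+o(1))sk_i$, $X=o(1)$ and $Y=T/s^2+o(1)$. The function $\Phi_p$ is holomorphic in $w$, and $|\Phi_p|\le\d^{1.8}$ at $w=0$. If $\|w\|_1\le\d^{1.7}$, then its second derivative has norm at most $C\d^{-1.5}$, and
\begin{equation}\label{Gamma}
\|\Gamma_p+\psi_p^2\|_\infty\le\d^{0.3}.
\end{equation}
\end{lemme}
\begin{proof}
Let $k^\pm=k_i(E^\pm)$, $\eta=(k^+-k^-)/(s(k^++k^-))$ and $y=\bE-e_i$. Then $|\eta|\le CQ/\rho$ by (\ref{lip}), and $|y|\le C\d^{1.5}$. A direct computation gives
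\begin{equation}\label{ui}
d_i=s(k^++k^-)(1+y\eta),\qquad su_i=\frac{y+s^2\eta}{1+y\eta}.
\end{equation}
The claims on $d_i$, $X$ and $Y$ follow. By (\ref{T}) the square root is holomorphic, and
$$\Phi_{p_i}=\bE-e_i(w)+O(\d^{1.85}).$$
This gives the bound at $w=0$. It also gives $|\Phi_p|\le C\d^{1.5}$, and hence the bound on the second derivative by Cauchy's estimate.

For $\|w\|_1\le\d^{1.7}$, the error term has derivative $O(\d^{0.35})$. The derivative of $e_i$ has kernel $f_i^2+O(\d^{1.7}/\rho)$. Finally $f_i^2=\psi_{p_i}^2+O(\d^{0.7})$ by Lemma \ref{glue}.
\end{proof}

\section{Convergence of the tuning scheme}\label{sec:tune}
The interval $J_k$ contains an interval of length $2m^{-4}$ which avoids the layers of Section \ref{sec:shift}. We take its right half as $J_{k+1}$, and work in its left half.

Put $\e_i=\d^{1.8+i/10}$. Let $i_*$ be the first index with $\e_i\le\d_{k+1}^{20}$, so that $i_*\le200M^2/m^2$. Let $h=m^{-7}$, and let $\tau_0$ be at distance $h$ from the left end. At step $i$ we use the nodes
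$$\cT_i=\{\tau_0+4i/Q+jh:\ 0\le j\le m^2\}.$$
The layers of half-width $1/Q$ around all these nodes are disjoint. So the potential is still zero on a layer when we use it.

\subsection{Controlling moments}
Put $d=\lceil m^{1/2}\rceil$ and $\Lambda=\exp(m^{1.7})$. Let $\cW'$ be the set of marked wells of the paired blocks of a cell of $\cC_1$. Let $\cT_i'$ be the set of times in $\cT_i+P\Z$ which lie in these wells.

\begin{lemme}\label{right}
Let $z$ be real and $\|w\|_1\le\d^{1.7}$, with $w$ real. For any real numbers $y_{p,j}$, $p\in\cW'$, $0\le j\le d$, there are real numbers $c_t$, $t\in\cT'_i$, with
$$\sum_tc_t\,(tQ^{-3})^j\,\Gamma_p(t)=y_{p,j},\qquad\sum_t|c_t|\le\Lambda\max|y_{p,j}| .$$
\end{lemme}
\begin{proof}
Let $v_{n,j}$, for $n\in\cW'$ and $j\le d$, be bounded by $1$. In the well $n$, we apply Lemma \ref{moments} of the appendix with $N=\lceil m^{1.6}\rceil$. It gives a measure $\varpi_n$ on the nodes whose moments in the variable $tQ^{-3}$ are the $v_{n,j}$. Passing to the local variable $u$ costs a factor at most $Q^{4d}$. So
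$$\|\varpi_n\|\le Q^{4d}(C/h)^{d+2N}\le\exp(m^{1.65}).$$
By (\ref{square}) and (\ref{Gamma}),
$$\sum_n\int(tQ^{-3})^j\,\Gamma_p\,d\varpi_n=-\sum_n{\sf B}_{pn}v_{n,j}+O\big(Q^{4d+1}(Cd)^d7^{-N}+Q\d^{0.3}e^{m^{1.65}}\big).$$
Here ${\sf B}$ is the direct sum of the matrices (H3) of the paired blocks. The error is linear in $v$. Its norm is at most $1/(2m)$, because $\log Q^{4d}\le Cm^{1.5}$. Since $\|{\sf B}^{-1}\|\le m$, the map from $v$ to the left hand side has an inverse of norm at most $2m$.
\end{proof}

\subsection{The iteration}
We construct potentials $W_i$ of size $(C_0,1/(100r^{(i)}))$ and nested bases $\cC^{(i)}$ of $r^{(i)}$-cells, such that
$$|\Phi_p(W_i^z)|\le\e_i\quad\hbox{on the cells of }\cC^{(i)},\qquad\|W_{i+1}-W_i\|_\infty\le\e_i^{0.98}.$$
The second bound gives $\|W_i-V'\|_\infty\le\d^{1.75}$. So Lemmas \ref{phi} and \ref{right} apply to $w=(W_i-V')^z$ on $[0,Q]$. We start with $W_0=V'$ and $\cC^{(0)}=\cC_1$. The numbers $\bE$ and $s$ stay fixed throughout.

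\paragraph{Holomorphic bounds.}
The functions $d_1$, $d_2$ and $(d_1d_2)^2(X^2+1-Y)$ are holomorphic and bounded by $e^{CQ}$ on the polydisc of a cell. At real points their moduli are at least $e^{-CQ}$, and $X^2+1-Y$ is within $0.02$ of $1/2$. Apply Lemma \ref{stab} to them, for all couples, and keep the subcells of ratio $Q^{-21}$ which contain a stable point. On the polydiscs of these subcells, $\Phi_p$ and $\Gamma_p(t)$ are holomorphic and bounded by $e^{CQ}$.

Apply Lemma \ref{stab} again, to the $\Phi_p$ and to the $\Gamma_p(t)$ with $t\in\cT_i'$. We obtain subcells on whose polydiscs $|\Phi_p|\le2\e_i$ and $|\Gamma_p(t)|\le C$.

\paragraph{Local solution.}
Cut these subcells into cells smaller by the factor $\ell=2^{\lceil m^{1.8}\rceil}$. In the coordinates of such a cell $\Delta$, the bounds hold for $|\z_1|,|\z_2|\le\ell$. We use Lemma \ref{right} at the centre of $\Delta$, and then Lemma \ref{jets} of the appendix. This gives real polynomials $\beta_{\Delta,t}$ of degree at most $d$, bounded by $4\Lambda\e_i$ on $[-1,1]$, such that on $\Delta$
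\begin{equation}\label{local}
\Big|\Phi_p+\sum_{t\in\cT_i'}\Gamma_p(t)\,\beta_{\Delta,t}(\z_1+tQ^{-3}\z_2)\Big|\le2\e_i\Big(\frac{C2^d\Lambda}\ell\Big)^{d+1}\le\d\,\e_i .
\end{equation}
Set $\beta_{\Delta,t}=0$ in the wells not in $\cW'$.

\paragraph{Realization.}
Apply Proposition \ref{sundial} to $\beta_{\Delta,t}/(4\Lambda\e_i)$, with the nodes $\cT_i$ and $Z=Q$. Put
$$W_{i+1}=W_i+g^{(i)},\qquad g^{(i)}=4\Lambda\e_i\sum_\tau g_\tau,$$
and let $\cC^{(i+1)}$ be the resulting family of cells. Then $r^{(i+1)}=r^{(i)}Q^{-92}/\ell$. Since $m^{-0.2}\le\g$, we get
\begin{equation}\label{freq}
1/r^{(i)}\le R^{203}\exp(im^{1.8})\le\e_i^{-C\g}.
\end{equation}
In particular the hypothesis $Z/r\le e^Q$ holds for $i<i_*$, and $g^{(i)}$ has size $(\e_i^{0.98},1/(100r^{(i+1)}))$.

On a layer, $W_i$ vanishes and there is no centre of a well. By (F2), $\Gamma_p(t+u)$ is there a linear combination of the functions $e^{\mu u}$ with $\mu\in\{0,\pm2\sqrt{-E^+},\pm2\sqrt{-E^-}\}$, and its coefficients are at most $e^{CQ}$. So (\ref{sun}), (\ref{local}) and Lemma \ref{phi} give, on the new cells,
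$$|\Phi_p(W_{i+1}^z)|\le\d\,\e_i+e^{CQ-Q^2}+C\d^{-1.5}(Q\e_i^{0.98})^2\le\d^{0.1}\e_i=\e_{i+1}.$$
This completes the step. It discards a proportion at most $CQ^{-2}$ of each cell, so all the steps together discard a proportion at most $1/Q$.

\subsection{End of the proof of Proposition \ref{step}}
Put $V_{k+1}=W_{i_*}$, and let $G_{k+1}$ be the union of the cells of $\cC^{(i_*)}$. By (\ref{freq}),
$$Q^3/r^{(i_*)}\le\exp(m^2+200M^2m^{-0.2})\le R_{k+1}.$$
So $G_{k+1}$ is a union of dyadic squares of side $1/R_{k+1}$. The same bound and the sizes of $g$ and the $g^{(i)}$ give a). We have already proved b).

The marked wells are those of $\cW'$, with $a'_{p_1}=E^-$ and $a'_{p_2}=E^+$. The type depends only on the cell of $\cC_1$, so there are at most $Q^3r_1^{-2}\le e^{m^2}$ types. The tower over $G_{k+1}$ covers $\T\times\cA_k$ up to measure $C/Q$. With (\ref{unpaired}) this gives c).

Let $z\in G_{k+1}$ and fix a couple. Put $v=\sqrt{1-T/s^2}$, which lies in $[0.69,0.72]$. We have $|\Phi_{p_i}|/s\le\d_{k+1}^{19}$. So (\ref{char}) and (\ref{ui}) give
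$$|F(E^\pm)|\le Cs^2\d_{k+1}^{19},\qquad e_1=\bE-sv+o(s),\qquad e_2=\bE+sv+o(s).$$
By (\ref{lip}), $F'=\pm2s+o(s)$ near $E^\pm$. Hence $H_{[0,Q]}(V_{k+1}^z)$ has an eigenvalue within $\d_{k+1}^{10}$ of each of $E^\pm$. By Lemma \ref{glue} it has no other eigenvalue within $4\rho$ of $\bE$. So each is isolated by at least $s\ge e^{-2M}$.

The mass of an eigenfunction on $B_1$ is the derivative $\dot E$ of its eigenvalue in the direction $1_{B_1}$. In this direction $\dot e_1=1+o(1)$ and $\dot e_2=o(1)$. The derivatives of $T$ are $O(s^2Q^2/\rho)=o(s)$. Differentiating $F=0$, we find that the mass is $(1\mp v)/2+o(1)$ for the eigenvalue near $E^\pm$. By Lemma \ref{glue} and orthogonality, for suitable signs,
\begin{equation}\label{mix}
\psi'_{p_1}=c\,\psi_{p_1}+c^*\psi_{p_2}+O(\d^{0.6}),\qquad\psi'_{p_2}=-c^*\psi_{p_1}+c\,\psi_{p_2}+O(\d^{0.6}),
\end{equation}
with $c^2+c^{*2}=1$ and $0.84\le c^2\le0.87$. The errors are bounded in $L^2$, and uniformly together with the first derivative.

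This proves d). It also completes (H1): the eigenfunctions of different couples are almost orthogonal, so their eigenvalues are distinct, and $|\psi'_p(p)|\ge1/(2m)$. Property (H2) follows from (\ref{nonres}) and (F2).

Finally (\ref{mix}) shows that the entries of the new matrix ${\sf B}'$ are those of $\Xi{\sf B}$ up to $O(\d^{1/2})$, where $\Xi$ is a direct sum of matrices
$$\begin{pmatrix}c^2&c^{*2}\\c^{*2}&c^2\end{pmatrix}.$$
Since $\|\Xi^{-1}\|\le3/2$, we get $\|{\sf B}'^{-1}\|\le2m\le M$, which is (H3).\hfill$\Box$

\section{Proof of the main theorem}
Apply Proposition \ref{step} for all $k$. A function of size $(\eta,\eta^{-C\g_k})$ has $C^r$ norm at most $C_r\eta^{1/2}$ once $k$ is large in terms of $r$. So a) shows that $V_k$ converges in $C^\infty$ to a potential $V$, with
$$\|V-V_k\|_\infty\le2\d_k^{0.9}.$$
Put $\cA_\infty=\bigcap\cA_k$ and $\Omega_\infty=\bigcap\Omega_k$. Let $H_z$ be the operator on $\R$ with potential $V^z$.

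\paragraph{The exponent.}
Let $\a\in\cA_\infty$ and $E\in I$. For each $j$, the potential $V$ is within $\rho_j/2$ of $V_{j+1}$. By (W$_j$) and Lemma \ref{growth} b), we have $|D_J(E+i\rho_k)|\ge e^{0.95|J|}$ for all $x$ and all sufficiently long $J$ with integer endpoints. So the exponent per unit time at $E+i\rho_k$ is at least $0.95$. By upper semicontinuity the same holds at $E$.

\paragraph{The band.}
For $P$ large, the Dirichlet and Neumann problems for $V_1$ on $[0,P]$ both have their first eigenvalue within $\theta/4$ of $-1$, and their second above $-1+2\theta$. By Dirichlet--Neumann bracketing, $I$ contains exactly one state of $H_z$ per period.

\paragraph{The set $\cK$.}
Let $\cK_k$ be the union of the closed intervals of radius $\d_k^{1/3}$ centred at the numbers $a_p$ of all the types of level $k$. By d) these sets decrease, and they lie in $I$. The set $\cK_k$ consists of at most $e^{m_k}$ intervals. So $\cK=\bigcap\cK_k$ has Hausdorff dimension zero.

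\paragraph{The continuous spectrum.}
Let $z\in\Omega_\infty$. For each $k$, the well in $[0,P]$ is marked in a block of level $k$, and these blocks increase with $k$. Let $\varphi_1$ be the function $\psi_p$ of the block of level $1$, which is supported in $[0,P]$. Using d) repeatedly, we obtain unit vectors $\varphi_k=\sum_pc_{k,p}\psi_p$ in the block of level $k$, with
$$\max_p|c_{k,p}|\le0.95^{k-1},\qquad\|\varphi_{k+1}-\varphi_k\|_2\le Q_k\d_k^{1/2}.$$
They converge to a unit vector $\varphi$ with $\|\varphi-\varphi_1\|_2\le\d_1^{1/3}$.

By (H2) and Lemma \ref{growth} c), a function $\psi_p$ of level $k$, cut off near the ends of its block, solves $(H_z-a_p)\psi=O(\d_k^{0.9})$. So its spectral projection on $\{|E-a_p|>\d_k^{1/3}\}$ has norm at most $\d_k^{1/2}$. By (H1), a given energy $E$ is within $\d_k^{1/3}$ of $a_p$ for at most one $p$ in the block. Therefore, for $j\le k$,
$$\|1_{\R\setminus\cK_j}(H_z)\varphi_k\|\le Q_k\d_k^{1/2},\qquad\|1_{\{E\}}(H_z)\varphi_k\|\le0.95^{k-1}+Q_k\d_k^{1/2}.$$
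Let $k\to\infty$. The spectral measure of $\varphi$ is carried by $\cK$ and has no atoms. As $\cK$ is a null set, this measure is singular continuous. If $\Pi_z$ is the projection on the singular continuous part of $H_z$ over $\cK$, then
\begin{equation}\label{trace}
\tr(1_{[0,P]}\Pi_z1_{[0,P]})\ge\|\Pi_z\varphi_1\|^2\ge1-2\d_1^{1/3}.
\end{equation}

\paragraph{Conclusion.}
By b) and c), the set $\Omega_\infty\cap(\T\times\cA_\infty)$ has measure at least $1-Cm_2^{-1/2}$. So, for $\a$ outside a set of measure $Cm_2^{-1/2}/\e$, we have $\a\in\cA_\infty$, and the slice of $\Omega_\infty$ at $\a$ has measure at least $1-\e/2$. For $m_0$ large the excluded measure is less than $\e/P$. For the remaining $\a$, the average of (\ref{trace}) over $x$ is at least $1-\e$.

Finally replace $V(t,y)$ by $P^2V(Pt,y)$, which is a function on $\T^2$. Frequencies and exponents are multiplied by $P$, energies are multiplied by $P^2$, and one period becomes a unit interval. Keeping the irrational frequencies in $[0,1]$, we obtain Theorem \ref{main}.\hfill$\Box$

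\section{Appendix}
\subsection{Stable points}
\begin{lemme}\label{stab}
Consider at most $Q^3$ functions $f$, holomorphic and bounded by $e^{Q^2}$ on the polydisc of a cell, where $Q$ is large. Outside a proportion $Q^{-2}$ of the cell, every point $\z$ is \emph{stable}, in the sense that each $f$ satisfies
$$|f(\z')-f(\z)|\le10^{-3}|f(\z)|+e^{-Q^2}\qquad\hbox{for complex $\z'$ with }\max|\z_i'-\z_i|\le Q^{-20}.$$
In particular this holds on the polydisc of the subcell of ratio $Q^{-21}$ which contains $\z$.
\end{lemme}
\begin{proof}
Let $\pi$ be the Taylor polynomial of $f$ of degree $n=Q^2$. Then $|f-\pi|\le e^{-2Q^2}$ for $|\z_i|\le2$. A polynomial $\pi_0$ in one variable, of degree at most $n$, satisfies $|\pi_0'|\le Q^{15}|\pi_0|$ at distance at least $nQ^{-15}$ from its roots. Apply this in both directions to all the partial derivatives of all the $\pi$. Outside a set of area $CQ^3n^4Q^{-15}$ we obtain $|\partial^\beta\pi|\le Q^{15|\beta|}|\pi|$ for every multi-index $\beta$. There Taylor's formula gives $|\pi(\z')-\pi(\z)|\le(e^{2Q^{-5}}-1)|\pi(\z)|$.
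\end{proof}

\subsection{Measures which do not see two exponentials}
\begin{lemme}\label{moments}
Let $u_0\in[0,1]$, let $h>0$ be small, and let $d,N\ge1$. Given real numbers $y_0,\dots,y_d$ bounded by $1$, there is a real measure $\varpi$ on $\{u_0+jh:0\le j\le d+2N\}$, depending linearly on $y$, such that $\|\varpi\|\le(C/h)^{d+2N}$ and, for $j\le d$,
$$\int u^jd\varpi=y_j,\qquad\Big|\int u^je^{\mu u}d\varpi\Big|\le(Cd)^d\,7^{-N}\quad\hbox{if }|\mu\mp2|\le1/20 .$$
\end{lemme}
\begin{proof}
Put $\xi=(e^{\mu h}-1)/h$. For a polynomial $\pi$ of degree at most $d+2N$, the function $e^{\mu u_0}\pi(\xi)$ is the Laplace transform of a measure on the given points. Take $\pi=\pi_0(\xi)(1-\xi^2/4)^N$, where $\pi_0$ is the Taylor polynomial of degree $d$, in the variable $\xi$, of
$$e^{-\mu u_0}(1-\xi^2/4)^{-N}\sum_jy_j\mu^j/j! .$$
The moments are then correct. The displayed function is at most $C(16/15)^N$ for $|\xi|\le1/2$. So the $j$-th coefficient of $\pi_0$ is at most $C2^j(16/15)^N$, which gives the bound on $\|\varpi\|$. If $|\mu\mp2|\le1/10$, then $|1-\xi^2/4|\le1/8$, and the Laplace transform is at most $C6^d7^{-N}$. Cauchy's estimate gives the last bound.
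\end{proof}

\subsection{Cancelling a jet by functions of one variable}
\begin{lemme}\label{jets}
Let $\Phi_p$ and $\Gamma_p(t)$ be finitely many functions, holomorphic for $|\z_1|,|\z_2|\le\ell$ and real for real $\z$, with $|\Phi_p|\le\e$ and $|\Gamma_p(t)|\le C$. Let $\sigma_t\in[0,1]$ and $\Lambda\ge1$. Assume that at $\z=0$ every real system
$$\sum_tc_t\sigma_t^j\Gamma_p(t)=y_{p,j}\qquad(\hbox{all }p,\ 0\le j\le d)$$
has a solution with $\sum|c_t|\le\Lambda\max|y_{p,j}|$. Put $\Lambda'=1+C2^d\Lambda$, and assume $\ell\ge2\Lambda'$. Then there are real polynomials $\beta_t$ of degree at most $d$, bounded by $2\Lambda\e$ on $[-1,1]$, such that
$$\Big|\Phi_p+\sum_t\Gamma_p(t)\beta_t(\z_1+\sigma_t\z_2)\Big|\le\e(\Lambda'/\ell)^{d+1}\qquad\hbox{for }|\z_1|,|\z_2|\le1 .$$
\end{lemme}
\begin{proof}
Use the variables $\eta=\z/\ell$. Suppose that the current residuals have no terms of degree less than $n\le d$, and are bounded by $\e\Lambda'^n$ on the unit bidisc. Write their parts of degree $n$ as $\sum_j\binom njy_{p,j}\eta_1^{n-j}\eta_2^j$; then $|y_{p,j}|\le\e\Lambda'^n$. Solve the system for these $y_{p,j}$, and subtract
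$$\sum_tc_t\Gamma_p(t)(\eta_1+\sigma_t\eta_2)^n .$$
The new residuals have no terms of degree less than $n+1$, and are bounded by $\e\Lambda'^{n+1}$. After the step $n=d$, Schwarz's lemma gives the estimate. On $[-1,1]$ the resulting polynomials satisfy $|\beta_t|\le\Lambda\e\sum_n(\Lambda'/\ell)^n\le2\Lambda\e$.
\end{proof}

\end{document}
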